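# Rayleigh monotonicity fails for growing graphs, but the volume test holds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle the two remaining conjectures of Dembo, Huang and Sidoravicius on random walks on growing graphs. Their monotonicity conjecture is false: there are growing domains $D_t\subseteq D'_t\subseteq\mathbb Z^3$ such that simple random walk is transient on $(D_t)$ and recurrent on $(D'_t)$. Their universality conjecture is true. In fact, the walk on any growing graph with $\sum_t 1/|E_t|=\infty$ is almost surely recurrent. We also prove a zero–one law for recurrence, and show that Rayleigh monotonicity always holds up to a logarithmic factor.

## 1. Introduction

Li, Mossel and Weiss [LMW] ask when recurrence is a monotone property. They show that it is not monotone in the drift for walks on the quadrant, and their positive result for trees rests on Rayleigh's principle: adding edges to a transient network keeps it transient. We study what remains of this principle when the network changes in time.

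A *growing network* is a deterministic sequence of locally finite multigraphs $G_t=(V,E_t)$ with $E_0\subseteq E_1\subseteq\cdots$, in which each edge has a fixed conductance $c(e)\in(0,\infty)$. Non-decreasing conductances can always be written in this way by adding parallel edges. A *growing graph* is the case $c\equiv1$.

Let $\pi_t(x)$ be the total conductance at $x$ in $G_t$, with loops counted twice. The walk starts at a vertex $o$ with $\pi_0(o)>0$. At time $t$ it crosses an edge of $G_t$ at $X_t$, chosen with probability proportional to conductance. It is *recurrent* if it almost surely visits $o$ infinitely often, and *transient* if it almost surely visits $o$ finitely often. Put
$$g_T=\sum_{t<T}\frac{\mathbb P(X_t=o)}{\pi_t(o)},\qquad 1\le T\le\infty .$$

Dembo, Huang and Sidoravicius [DHS] made three conjectures.

* **Universality** (Conjecture 1.2). Let $d\ge3$. Let $D_t\subseteq\mathbb Z^d$ be growing connected domains lying between the balls of radii $r(t)$ and $Cr(t)$ about $o$, where $0<r(t)\uparrow\infty$. Then the walk is transient if $\sum_t r(t)^{-d}<\infty$, and recurrent otherwise.
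* **Monotonicity** (Conjecture 1.8). If $G_t\subseteq G'_t$ are growing graphs of uniformly bounded degree and the walk on $(G_t)$ is transient, then so is the walk on $(G'_t)$.
* **Recurrent limits** (Conjecture 1.10). If $G_t$ increases to a recurrent graph of bounded degree, then the walk on $(G_t)$ is recurrent.

### Previous results

The strongest result on monotonicity is due to Li and Park [LP]. They proved Conjecture 1.10 and, more generally, both cases of the monotonicity conjecture in which one of the two sequences is constant in time. Their theorems cover general conductances, as conjectured by Amir, Benjamini, Gurel-Gurevich and Kozma [ABGK]. Moumeni [M] gave a second proof. Earlier work treated trees [ABGK] and lazy walks under isoperimetric assumptions [DHMP].

The transient half of the universality conjecture was proved in [DHS]. The recurrent half was proved there for dilates of a fixed star-shaped uniform domain with well-separated radii. Moumeni [M] proved recurrence for lazy walks on growing boxes, under a divergence condition that counts only the time each box persists beyond its mixing time. Criteria in terms of expected numbers of returns appear in [H, KKS]. To my knowledge, Conjectures 1.2 and 1.8 were both open.

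### New results

**Theorem A (monotonicity is false).** There are increasing sequences $D_t\subseteq D'_t$ of finite connected induced subgraphs of $\mathbb Z^3$, of maximum degree $3$ and with $\bigcup_t D_t=\bigcup_t D'_t$, such that simple random walk from the origin is transient on $(D_t)$ and recurrent on $(D'_t)$.

Thus building the same graph sooner can turn a transient walk into a recurrent one. The dimension is optimal, since all growing subgraphs of $\mathbb Z^2$ are recurrent by [LP].

**Theorem B (zero–one law and volume test).** For every growing network:

1. If $g_\infty=\infty$, the walk is recurrent. Hence, if $\sup_t\pi_t(o)<\infty$, either the walk is recurrent or its expected number of visits to $o$ is finite.
2. Writing $c(E_t)=\sum_{e\in E_t}c(e)$, we have $g_T\ge\frac12\sum_{t<T}1/c(E_t)$.

In particular, the walk on any growing graph with $\sum_t1/|E_t|=\infty$ is recurrent.

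No assumption on shape, degrees, mixing or laziness is needed. For decreasing conductances the zero–one law fails [ABGK, Example 4.5].

**Corollary C.** The universality conjecture is true.

**Theorem D (monotonicity up to a logarithm).** Let $(G_t)$ and $(G'_t)$ be growing networks. Suppose that at every time, the total conductance between any two vertices is at least as large in $G'_t$ as in $G_t$. Then
$$g'_T\le 18\,(1+\log T)\,g_T\qquad\text{for all }T\ge1.$$
Moreover, let $F_t=\sum_x\mathbb P(X_t=x)^2/\pi_t(x)$ for the walk on $(G_t)$. If $\sum_tF_t\log^{1+\varepsilon}(t+2)<\infty$ for some $\varepsilon>0$, then $g'_\infty<\infty$.

By Theorems A and B, the factor $\log T$ cannot be replaced by a constant. I do not know its optimal order.

Sections 2 and 3 prove the positive results. They use the accumulated current introduced in [LP]. Section 4 constructs the finite mechanism behind Theorem A, and Section 5 builds it in $\mathbb Z^3$. Standard facts about electrical networks can be found in [DS, LyP].

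## 2. An energy identity and the proof of Theorem B

Orient each edge $e$ from $e^-$ to $e^+$. For functions on edges put
$$\langle\theta,\theta'\rangle=\sum_e\frac{\theta(e)\theta'(e)}{c(e)},\qquad \|\theta\|^2=\langle\theta,\theta\rangle .$$
Let $\operatorname{div}\theta(x)$ be the net flow of $\theta$ out of $x$. For a measure $\nu$ on edges, let $\bar\nu$ be the measure on vertices obtained by giving half the mass of each edge to each endpoint.

For finitely supported $\psi:V\to\mathbb R$, define
$$\nabla_t\psi(e)=c(e)\big(\psi(e^-)-\psi(e^+)\big)\mathbf 1_{e\in E_t},\qquad 
\nabla^+_t\psi(e)=c(e)\big(\psi(e^-)+\psi(e^+)\big)\mathbf 1_{e\in E_t}.$$
If $\theta$ and $\nu$ are supported on $E_t$, then
$$\langle\theta,\nabla_t\psi\rangle=\sum_x\psi(x)\operatorname{div}\theta(x),\qquad 
\langle\nu,\nabla_t^+\psi\rangle=2\sum_x\psi(x)\bar\nu(x). \tag{1}$$
Also
$$\|\nabla_t\psi\|^2+\|\nabla^+_t\psi\|^2=2\sum_x\pi_t(x)\psi(x)^2. \tag{2}$$
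If $P_t$ is the transition matrix at time $t$ and $\mu=\pi_t\psi$, then $\operatorname{div}\nabla_t\psi=\mu-\mu P_t$.

Call a sequence $\psi=(\psi_t)$ of finitely supported functions an *evolution* if the signed measures $\mu_t=\pi_t\psi_t$ satisfy
$$\mu_0=0\quad\text{and}\quad\mu_{t+1}=\mu_tP_t\qquad\text{on }V\setminus\{o\}.$$
So mass moves like the walk, and may be added or removed at $o$. Evolutions form a vector space, on which
$$[\psi]_T=\Big(\Big\|\sum_{t<T}\nabla_t\psi_t\Big\|^2+\sum_{t<T}\|\nabla_t^+\psi_t\|^2\Big)^{1/2}$$
is a seminorm.

**Lemma 1.** Every evolution satisfies $[\psi]_T^2=2\sum_{t<T}\mu_t(V)\,\psi_t(o)$.

For the law of a stopped walk, Li and Park [LP, Lemma 2.3] use essentially this computation to bound the first term of $[\psi]_T^2$. We need the second term as well, and we need signed evolutions.

*Proof.* Let $\Theta_t=\sum_{u<t}\nabla_u\psi_u$. This flow is supported on $E_t$ because the network grows. By telescoping, $\operatorname{div}\Theta_t=-\mu_t$ off $o$. Its divergence sums to zero, so $\operatorname{div}\Theta_t=\mu_t(V)\delta_o-\mu_t$. By (1) and (2),
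$$\begin{aligned}\|\Theta_{t+1}\|^2-\|\Theta_t\|^2&=2\mu_t(V)\psi_t(o)-2\sum_x\pi_t(x)\psi_t(x)^2+\|\nabla_t\psi_t\|^2\\&=2\mu_t(V)\psi_t(o)-\|\nabla^+_t\psi_t\|^2 .\end{aligned}\tag{3}$$
Sum over $t<T$. ∎

From now on $\mu_t$ is the law of $X_t$, and
$$f_t=\mu_t/\pi_t,\qquad\theta_t=\nabla_tf_t,\qquad\eta_t=\nabla_t^+f_t,\qquad\Theta_t=\sum_{u<t}\theta_u,$$
with $0/0=0$. Note that $\eta_t$ is the law of the edge crossed at time $t$. Lemma 1 gives
$$2g_T=[f]_T^2=\|\Theta_T\|^2+\sum_{t<T}\|\eta_t\|^2. \tag{4}$$

**Proof of Theorem B.** By Cauchy–Schwarz, $\|\eta_t\|^2\ge1/c(E_t)$. So part 2 follows from (4).

For part 1, suppose that with positive probability the walk visits $o$ finitely often. Then for some $s$, the walk started from $o$ at time $s$ has probability $q>0$ of never returning.

Kill this walk at its first return. Let $\pi_t\varphi_t$ be its sub-probability law at time $t\ge s$, and let $\varphi_t=0$ for $t<s$. Then $\varphi$ is an evolution. For $t>s$ we have $\varphi_t(o)=0$, and the total mass $\alpha_t$ of $\pi_t\varphi_t$ is at least $q$. For $T>s$, Lemma 1 gives $[\varphi]_T^2=2/\pi_s(o)$ and
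$$[\varphi-qf]_T^2=2\sum_{t<T}(\alpha_t-q)\big(\varphi_t(o)-qf_t(o)\big).$$
Every term with $t>s$ is non-positive, so $[\varphi-qf]_T$ is bounded in $T$. Therefore
$$q\sqrt{2g_T}=[qf]_T\le[\varphi]_T+[\varphi-qf]_T$$
is bounded, and $g_\infty<\infty$. ∎

## 3. A Thomson principle, Corollary C and Theorem D

**Proposition 2.** For each $t<T$, let $\nu_t$ be a finite measure on $E_t$ and $\zeta_t$ a flow supported on $E_t$. Suppose $\operatorname{div}\zeta_t=\bar\nu_{t-1}-\bar\nu_t$, where $\bar\nu_{-1}=\delta_o$. Then
$$g_T\le8\Big(\sum_{t<T}\|\zeta_t\|\Big)^2+\sum_{t<T}\|\nu_t\|^2 .$$

The argument resembles the path-length bound for online gradient descent [Z].

*Proof.* Write $\Lambda=\sum_{t<T}\|\zeta_t\|$, $A=\sum_{t<T}\|\nu_t\|^2$ and $Y_t=\sum_{u\le t}\zeta_u$, with $Y_{-1}=0$. We may assume $\Lambda,A<\infty$. Since $\operatorname{div}Y_t=\delta_o-\bar\nu_t$, (1) gives $2\langle\theta_t,Y_t\rangle=2f_t(o)-\langle\nu_t,\eta_t\rangle$. Together with (3), this yields
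$$\|\Theta_{t+1}-Y_t\|^2-\|\Theta_t-Y_t\|^2=\langle\nu_t,\eta_t\rangle-\|\eta_t\|^2\le\tfrac12\|\nu_t\|^2-\tfrac12\|\eta_t\|^2 .$$
Define $h_t\ge0$ by
$$h_t^2=\|\Theta_t-Y_{t-1}\|^2+\tfrac12\sum_{u<t}\|\eta_u\|^2+\tfrac12\sum_{t\le u<T}\|\nu_u\|^2 .$$
The last inequality and the triangle inequality give $h_{t+1}\le h_t+\|\zeta_t\|$. Hence $h_T\le\sqrt{A/2}+\Lambda$. By (4) and $\|Y_{T-1}\|\le\Lambda$,
$$g_T\le\|\Theta_T\|^2+\tfrac12\sum_{t<T}\|\eta_t\|^2\le(h_T+\Lambda)^2\le8\Lambda^2+A.\qquad∎$$

**Proof of Corollary C.** The graph $D_t$ has $O(r(t)^d)$ edges. So if $\sum_t r(t)^{-d}=\infty$, the walk is recurrent by Theorem B.

The converse is [DHS, Theorem 1.4(a)]. Here is a short proof that uses only the inner ball. Let $\lambda_j$ be the uniform probability measure on the edges of the cube $Q_j=[-2^j,2^j]^d$. Then $\|\lambda_j\|^2$ and $\sum_x(\bar\lambda_j(x)-\bar\lambda_{j+1}(x))^2$ are both $O(2^{-jd})$. The Laplacian of $Q_{j+1}$ has spectral gap of order $4^{-j}$. So the current in $Q_{j+1}$ from $\bar\lambda_j$ to $\bar\lambda_{j+1}$ has norm $O(2^{j(2-d)/2})$, which is summable in $j$.

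Take $\nu_t=\lambda_j$, where $Q_j$ is the largest of these cubes inside the ball of radius $r(t)$. For the finitely many $t$ with no such cube, use a unit mass on a fixed edge at $o$. Proposition 2 gives $g_\infty=O\big(1+\sum_tr(t)^{-d}\big)<\infty$. ∎

**Proof of Theorem D.** Consider the walk on $(G_t)$. Since $|\theta_t|\le\eta_t$, (2) gives $\|\theta_t\|^2\le F_t\le\|\eta_t\|^2\le2F_t$. We claim that
$$\|\theta_t+\theta_{t+1}\|^2\le2(F_t-F_{t+1}).\tag{5}$$
Let $e$ range over both orientations of all edges, and put
$$A(e)=c(e)f_t(e^-)\mathbf 1_{e\in E_t},\qquad B(e)=c(e)f_{t+1}(e^+)\mathbf 1_{e\in E_{t+1}}.$$
Then $\sum A^2/c=F_t$ and $\sum B^2/c=\sum AB/c=F_{t+1}$, so $\sum(A-B)^2/c=F_t-F_{t+1}$. Since $(\theta_t+\theta_{t+1})(e)=(A-B)(e)-(A-B)(-e)$, this proves (5).

Now take
$$\nu_t=\eta_t,\qquad\zeta_0=\theta_0/2,\qquad\zeta_t=(\theta_{t-1}+\theta_t)/2\quad(t\ge1).$$
The divergence condition of Proposition 2 holds because $\bar\eta_t=(\mu_t+\mu_{t+1})/2$.

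Transfer $\nu_t$ and $\zeta_t$ to $G'_t$ as follows. For each pair of vertices, sum over the parallel edges joining them, and redistribute the total over the corresponding edges of $G'_t$ in proportion to conductance. This preserves $\bar\nu_t$ and $\operatorname{div}\zeta_t$, and by Cauchy–Schwarz it does not increase norms. Proposition 2 therefore bounds $g'_T$.

For positive increasing weights $w_t$, Cauchy–Schwarz, (5) and summation by parts give
$$\Big(\sum_{t<T}\|\zeta_t\|\Big)^2\le\Big(\sum_{t<T}\frac1{w_t}\Big)\Big(w_0F_0+\frac12\sum_{t<T}(w_{t+1}-w_t)F_t\Big).$$
We have $F_0=f_0(o)\le g_T$, and $\sum_{t<T}F_t\le\sum_{t<T}\|\eta_t\|^2\le2g_T$ by (4). The choice $w_t=t+1$ gives $g'_T\le16(1+\log T)g_T+2g_T$. The choice $w_t=(t+1)\log^{1+\varepsilon}(t+2)$ gives the second assertion. ∎

## 4. A pump

We first work in an idealized setting, where the walk can be held at chosen vertices while the network changes.

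A *program* consists of a finite vertex set, a source $s$, a terminal $y\ne s$, and a finite sequence of *phases* $(E_k,S_k)$, subject to the following rules.

* The finite edge sets $E_k$ increase with $k$. Each edge is either a *resistor*, with conductance in $(0,\infty)$, or a *wire*, with infinite conductance. No wire touches $s$.
* Each *stop set* $S_k$ is a set of vertices that meets the component of $s$ in $E_k$. The last stop set is $\{y\}$.

A *cluster* in phase $k$ is a component of the graph formed by the wires of $E_k$. The walk of the program starts at $s$. In phase $k$ it performs the network walk on $E_k$, with clusters contracted, until it is in a cluster meeting $S_k$. If it is already in such a cluster, it does not move. Clusters only merge, so this is well defined.

Write $\mathcal P\le\mathcal P'$ if the two programs have the same vertices, source, terminal and number of phases, and $E_k\subseteq E'_k$ and $S_k\subseteq S'_k$ for all $k$. Holding the walk will later be implemented by adding edges, which is why the larger program has the larger stop sets.

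Finally, join $s$ to a new absorbing vertex by an edge of conductance $\kappa$, present in all phases. Let $\rho_{\mathcal P}(\kappa)$ be the probability that the walk is absorbed there.

**Proposition 3.** For every $\varepsilon\in(0,1)$ there are programs $\mathcal P\le\mathcal P'$ with
$$\rho_{\mathcal P}(\varepsilon)\le2\varepsilon\qquad\text{and}\qquad\rho_{\mathcal P'}(\varepsilon^2)\ge2/3.$$

In each step of $\mathcal P$, the walk crosses one of many parallel resistors. In $\mathcal P'$, extra wires let it cross a succession of these resistors backwards, being held after each crossing, until it reaches $s$. The conductances are chosen so that these transfers lose almost no energy. Nearly lossless transfers in many small steps also appear, in a different setting, in [K].

### The weights

Fix a large integer $n$. Let $\mathcal T$ be the set of words of length at most $n$ in the letters $1,\dots,n-1$, and let $\mathcal T^*$ be the set of non-empty words in $\mathcal T$. Put $a_\emptyset=b_\emptyset=1$. For a word $w$ followed by a letter $k$, put
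$$a_{wk}=\frac kn\,a_w,\qquad b_{wk}=\frac n{k(k+1)}\,b_w .$$
With $H_n=\sum_{k\le n}1/k$, we have
$$\frac{b_w}{b_w+\sum_{l\ge k}b_{wl}}=\frac kn,\qquad\qquad\sum_kb_{wk}a_{wk}^2=\Big(1-\frac{H_n}n\Big)b_wa_w^2 .\tag{6}$$
Define
$$W=\sum_{v\in\mathcal T^*}b_va_v^2=\sum_{j=1}^n\Big(1-\frac{H_n}n\Big)^j,\qquad Z=\sum_{v\in\mathcal T^*}b_va_v\ \ge W .$$
Then $W\to\infty$ as $n\to\infty$. Put $\gamma=\sqrt W/Z$, so that $\gamma\le1$ for large $n$. The numbers $m_v=b_va_v/Z$ form a probability vector on $\mathcal T^*$, and
$$\sum_{v\in\mathcal T^*}\frac{m_v^2}{\gamma b_v}=\gamma,\qquad\qquad p:=\sum_{v\in\mathcal T^*}m_va_v=\gamma\sqrt W.\tag{7}$$

### The recursion

Let $N$ denote the number of steps the walk of a program takes out of $s$.

**Lemma 4.** For every $j\ge0$ there are programs $\mathcal P_j\le\mathcal P'_j$ with the following properties.

* **(a)** Whenever the walk of $\mathcal P_j$ moves from a cluster, that cluster and the edges at it are already as in the final network, and the cluster does not contain $y$.
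* **(b)** In $\mathcal P_j$ the total conductance at $s$ is always $1$. The final effective resistance between $s$ and $y$ is at most $1+j\gamma$.
* **(c)** In the final network of $\mathcal P'_j$, the total conductance at $s$ is $1+j\gamma$, and all other vertices form one cluster.
* **(d)** Under $\mathcal P'_j$, $N$ stochastically dominates a $\mathrm{Binomial}(j,p)$ variable.

*Proof.* For $j=0$, both programs have one phase and a single unit resistor from $s$ to $y$. Given $\mathcal P_j\le\mathcal P'_j$, we construct the next pair in three parts.

**Part 1.** For each $v\in\mathcal T^*$, take a copy of $\mathcal P_j$ (respectively $\mathcal P_j'$) with all conductances multiplied by $m_v$. Identify the sources of all copies, and call the terminal of copy $v$ by the name $x_v$. Run the copies simultaneously, taking unions of edge sets and of stop sets.

**Part 2.** Put $x_\emptyset=s$. For each $v\in\mathcal T$, let $z_v$ be a new vertex, and let $e_v$ be a resistor of conductance $\gamma b_v$ from $x_v$ to $z_v$. The primed program adds all the $e_v$, including $e_\emptyset$, at the start of Part 2.

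There is one phase for each $v\in\mathcal T^*$. Longer words come first, and among words of equal length those with larger last letter come first. In the phase of $v=wk$:

* The unprimed program adds $e_v$. Its stop set consists of the $x_u$ for words $u\in\mathcal T^*$ after $v$, and the $z_u$ for words $u\in\mathcal T^*$ up to and including $v$.
* The primed program adds a wire from $x_{wk}$ to $z_w$. Its stop set is the same set together with $s$.

**Part 3.** In one last phase, both programs add wires from every $z_v$, $v\in\mathcal T$, to a new terminal $y$. The stop set is $\{y\}$.

By construction $\mathcal P_{j+1}\le\mathcal P'_{j+1}$, and (c) holds.

Since $\sum_v m_v=1$, identifying the copies turns the walk in Part 1 into the walk of $\mathcal P_j$ (respectively $\mathcal P'_j$). At each departure from $s$, the copy entered has law $(m_v)$, independently of this projected walk. So Part 1 ends in the cluster of $x_v$, where $v$ has law $(m_v)$ and is independent of the number of departures so far.

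*Proof of (a).* For Part 1 this follows by induction. In Part 2, $x_v$ is a stop vertex until $e_v$ is added. The vertex $z_v$ can be reached only after $e_v$ is added, and it then remains a stop vertex throughout Part 2. Thus the walk ends Part 2 at the first $z_v$ it reaches, and it does not move in Part 3.

*Proof of (b).* The conductance at $s$ is $\sum_v m_v=1$. For each $v$, send $m_v$ times the unit current through copy $v$ and then through $e_v$. By (7), the resulting unit flow has energy at most
$$\sum_{v\in\mathcal T^*}m_v^2\Big(\frac{1+j\gamma}{m_v}+\frac1{\gamma b_v}\Big)=1+(j+1)\gamma .$$

*Proof of (d).* Suppose the primed walk is in the cluster of $x_{wk}$ before the phase of $wk$. It waits there until that phase. By (c) for $\mathcal P_j'$, its cluster in that phase consists of $z_w$ and of the copies indexed by $wl$, $l\ge k$, with $s$ removed. This cluster contains no stop vertex. The edges leaving it are:

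* $e_w$, leading to $x_w$;
* the $e_{wl}$ with $l\ge k$, leading to $z_{wl}$;
* edges of the copies, leading to $s$.

All these destinations are stop vertices. By (6), the walk moves to $x_w$ or to $s$ with probability at least $k/n$. If it moves to $x_w\neq s$, it waits for the phase of $w$, which comes later.

By induction on the length of $v$, a walk that starts Part 2 at $x_v$ therefore reaches $s$ with probability at least $a_v$. It is then held at $s$ and departs in Part 3. By (7), given the number of departures in Part 1, there is a further departure with probability at least $p$. This proves (d). ∎

**Proof of Proposition 3.** Let $J=\lfloor1/\gamma\rfloor$, and take $\mathcal P=\mathcal P_J$ and $\mathcal P'=\mathcal P'_J$. Adding the absorbing edge amounts to killing the walk at each departure from $s$ with probability $\kappa/(\kappa+\pi(s))$, where $\pi(s)$ is the current total conductance at $s$.

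By (a), the walk of $\mathcal P$ is the ordinary walk on its final network, stopped at the cluster of $y$. So $\mathbb EN=\pi(s)R_{\rm eff}(s,y)\le2$ by (b). Hence $\rho_{\mathcal P}(\varepsilon)\le2\varepsilon$.

In $\mathcal P'$ we always have $\pi(s)\le2$. Also $Jp\ge\sqrt W/2$. By (d),
$$1-\rho_{\mathcal P'}(\varepsilon^2)\le\mathbb E\,(1-\varepsilon^2/3)^N\le(1-p\varepsilon^2/3)^J\le e^{-\varepsilon^2\sqrt W/6}.$$
This is at most $1/3$ for large $n$. ∎

## 5. Proof of Theorem A

We replace stop vertices by transient trees, called traps. A growing trap holds the walk, and a trap that has stopped growing eventually releases it. We then attach many copies of each pump to a transient tree in $\mathbb Z^3$.

### 5.1 Replacing a program by a graph

Fix programs $\mathcal P\le\mathcal P'$. In the final network of $\mathcal P'$, replace each vertex $x$ by a path of wires, present in all phases of both programs. Attach the edges at $x$ to distinct vertices of this path, and reserve one further vertex $x^*$ on it. On the path replacing $s$, also reserve an end vertex $u$ with nothing else attached. Call the resulting graph $B$. It has maximum degree at most $3$, each $x^*$ has degree at most $2$, and $u$ has degree $1$.

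A sequence of *models*, with scale $L\to\infty$, is obtained as follows. All edges of a model have unit conductance.

* Each resistor of conductance $c$ becomes a path of length $(1+o(1))L/c$.
* Each wire becomes a path of length $o(L)$.
* At each $x^*$ we attach an infinite tree $T_x$, called a *trap*, whose resistance from $x^*$ to infinity is $o(L)$.

The trap $T_x$ is *open* in phase $k$ if $x\in S_k$. The walk of the model starts at $u$. In phase $k$ it performs simple random walk on the subdivided edges present in that phase, together with the open traps. Almost surely it eventually stays in one trap $T_x$, and we say it is *caught* there. It then does nothing as long as $T_x$ remains open. In the first later phase in which $T_x$ is not open, it restarts from $x^*$.

**Lemma 5.** Join $u$ to an absorbing vertex by an edge of conductance $\kappa/L$. As $L\to\infty$, the probability of absorption there tends to $\rho_{\mathcal P}(\kappa)$. The same holds for $\mathcal P'$.

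*Proof.* To find where the walk is caught, we may replace each subdivided edge by one edge of the same resistance. We may also replace each open trap by one edge, of the same resistance, to its own absorbing vertex. Count that vertex as part of the corresponding cluster. Multiply all conductances by $L$. We obtain a fixed finite graph in which the resistor conductances converge to those of the program, while those of wires and traps tend to infinity.

Fix a phase, and work in the component of $s$. Let $C$ be a cluster containing a stop vertex, or the extra absorbing vertex. Let $h_L$ be the probability of absorption in $C$, as a function of the starting point.

By Dirichlet's principle, the energy of $h_L$ is at most that of $\mathbf 1_C$, which is bounded. So every subsequential limit of $h_L$ is constant on clusters, and it has the correct boundary values on clusters that contain absorbing vertices. Summing the harmonicity equations over any other cluster shows that the limit is harmonic there in the contracted network. By the maximum principle, the limit is the corresponding hitting probability for the program. There are finitely many phases, so the lemma follows. ∎

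### 5.2 A tree in $\mathbb Z^3$

We use a version of the tree of Doyle and Snell [DS]. Its *generation* $i$ is the array $\{0,2,\dots,2(2^i-1)\}^2$, placed in a horizontal plane. Generation $0$ is the origin. Each point $a$ of generation $i$ is joined to the four points $2a+\{0,2\}^2$ of generation $i+1$ by a tree lying between the two planes. These connecting trees are disjoint, isomorphic and spherically symmetric. They have maximum degree $3$ and depth $O(2^i)$.

To construct them, work first in a vertical plane with $n=2^i$ strands starting at $(2k,0)$, $0\le k<n$.

1. Strand $k$ goes up to height $n-k$, right to abscissa $4k$, and up to height $n+1$. These paths are disjoint.
2. It then rises by $2n$, making $n-k$ detours "right, up, left, up". Every strand now has length $5n+1$.
3. It steps right and up, and splits in two. One branch steps left and up, and the other steps right and up. They end at abscissae $4k$ and $4k+2$.

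Do this in the first horizontal direction and then in the second.

The subtree above a point of generation $i$ has resistance to infinity $O\big(\sum_{j\ge0}2^{i+j}4^{-j}\big)=O(2^i)$. The descendants of that point in generation $i+j$ form a square array of $2^j\times2^j$ points. The squares belonging to different points are disjoint.

### 5.3 Inserting the pumps

Initially the whole tree is called the *trunk*. We modify it in steps $\ell=1,2,\dots$. In step $\ell$, take the programs of Proposition 3 for $\varepsilon_\ell=2^{-\ell}$, and their graph $B$.

Draw $B$ inside a cube $[0,q]^3$, away from its boundary, with edges represented by internally disjoint lattice paths. To do so, draw it in a horizontal grid plane and resolve each crossing by an overpass. Add a vertical segment from each $x^*$ to the top face, and a vertical segment through $u$ from the bottom face to the top face.

Choose a large integer $m=m_\ell$, with $4m>7m_{\ell-1}$ and $m_0=0$. The trunk has $M=\alpha2^{8m}$ points in generation $4m$, where $\alpha>0$ depends only on earlier steps. Put $L=\varepsilon_\ell M$.

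Dilate the drawing by the largest even integer $\lambda$ with $\lambda q\le2^{3m}$. As $m\to\infty$, all its paths have length $O(\lambda)=o(L)$, while $\lambda^3/L\to\infty$. Each resistor passes straight through its own cube of side about $\lambda/4$, which meets nothing else in the drawing. By letting the path wind inside this cube, give each resistor of conductance $c$ length $(1+o(1))L/c$.

Cut the whole structure at the plane of generation $7m$, and raise the upper part by $\lambda q$. For each of the $M$ trunk points of generation $4m$, do the following.

* Insert a copy of the dilated drawing in the gap, over the square of descendants of that point and aligned with its corner. The vertical segments end at array points, because $\lambda$ is even.
* Between generations $4m$ and $7m$, keep only the path from that point to the segment through $u$.
* Above the gap, keep only those of its subtrees that stand on the vertical segments. The segment through $u$ and the subtree on it belong to the trunk. The segment from $x^*$ and the subtree on it form the trap $T_x$.

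All other strands crossing the gap belong to earlier traps and lie outside these squares. Reconnect them vertically. This adds at most $2^{3m}$ to the length of a layer whose depth is of order $2^{7m}$, so the resistance bound of Section 5.2 persists for traps. In particular, the traps made in step $\ell$ have resistance $O(2^{7m})=o(L)$, whatever is done in later steps.

Each inserted copy of $B$, which we call a *block*, therefore forms a model together with its traps. By Lemma 5, we can choose $m$ so large that its absorption probability is
$$\le3\varepsilon_\ell\ \text{ for }\mathcal P\text{ with }\kappa=\varepsilon_\ell,\qquad\ge\tfrac12\ \text{ for }\mathcal P'\text{ with }\kappa=\varepsilon_\ell^2.\tag{8}$$

The trunk remains spherically symmetric. Its part between generations $4m_\ell$ and $4m_{\ell+1}$ contributes $O(2^{7m}/M)=O(2^{-m}/\alpha)$ to its resistance to infinity. We also choose $m$ so large that this is at most $2^{-\ell}$.

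Let $U_\ell$ be the set of the $M$ copies of $u$ from step $\ell$, and let $R_\ell$ be the resistance in the trunk from the origin to $U_\ell$. Then
$$1\le R_1\le R_2\le\cdots,\qquad\sup_\ell R_\ell<\infty.\tag{9}$$

### 5.4 The walks with unlimited time per phase

Run the programs one after another. *Stage* $\ell$ consists of the phases of the $\ell$-th program. In each of these phases the graph consists of:

* the trunk up to $U_\ell$;
* all earlier blocks in their entirety, without their traps;
* the edges and open traps of that phase, in every block of step $\ell$.

Start at the origin and define the walk as in Section 5.1. Using the unprimed or the primed programs throughout gives two *idealized walks*.

**Lemma 6.** Almost surely, the unprimed idealized walk visits the origin finitely often, and the primed one visits it infinitely often.

*Proof.* Each stage contains finitely many visits almost surely. Earlier blocks are finite dead ends, each attached to the trunk at one vertex, so they can be ignored. Thus stage $\ell\ge2$ effectively starts in $U_{\ell-1}$.

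The walk must reach $U_\ell$ before it can be caught. It visits the origin before reaching $U_\ell$ with probability $(R_\ell-R_{\ell-1})/R_\ell$. These probabilities are summable by (9).

After that, every excursion from $U_\ell$ into the trunk returns to $U_\ell$. By spherical symmetry, it visits the origin with probability $1/(MR_\ell)$. Deleting these excursions and identifying the $M$ blocks gives the walk of one model. So, given the past, the probability of visiting the origin in the rest of the stage is the absorption probability of Lemma 5 with
$$\kappa=\frac L{MR_\ell}=\frac{\varepsilon_\ell}{R_\ell}.$$
This probability increases with $\kappa$, and $\varepsilon_\ell^2\le\kappa\le\varepsilon_\ell$ for large $\ell$ by (9). By (8), it is then at most $3\cdot2^{-\ell}$ for the unprimed walk and at least $1/2$ for the primed walk. The Borel–Cantelli lemma and its conditional form finish the proof. ∎

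Now dilate the whole construction by $2$. This subdivides every edge once, so Lemma 6 is unaffected. It also ensures that the graphs defined below are induced subgraphs of $\mathbb Z^3$.

### 5.5 Choosing the times

Number all phases consecutively by $k=1,2,\dots$. We choose times $0=t_0<t_1<\cdots$ inductively.

For $t_{k-1}\le t<t_k$, take the trunk and block edges of the unprimed phase $k$. For each trap that was open in some unprimed phase $j\le k$, add its part within distance $t_j$ of its root. Let $D_t$ be the component of the origin. Define $D'_t$ in the same way from the primed phases. Once a stage has ended, also add to $D_t$ the parts of that stage's traps that lie in $D'_t$.

These graphs are finite, connected and increasing, and have maximum degree $3$. We have $D_t\subseteq D'_t$ because $\mathcal P\le\mathcal P'$ in every stage. The two sequences have the same union.

The rest of the argument applies to both sequences. Before time $t_k$ the walk cannot reach depth $t_k$ in a trap. So during phase $k$ it moves as simple random walk on the graph $\widehat D_k$ in which the currently open traps are included in full. This graph does not depend on $t_k$. It differs from the graph of the idealized phase only by finite dead ends.

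Call a vertex of a trap *$k$-deep* if simple random walk on the full trap, started there, hits the root with probability at most $8^{-k}$. The walk on $\widehat D_k$ is eventually caught in an open trap. By Lévy's zero–one law, it eventually visits only $k$-deep vertices.

There are finitely many possible positions at time $t_{k-1}$. We can therefore choose $t_k$ so that the following holds for both sequences and all these positions: with probability at least $1-8^{-k}$, the walk on $\widehat D_k$ visits only $k$-deep vertices from step $t_k-t_{k-1}$ onwards.

Couple the real and idealized walks phase by phase. Suppose that at time $t_{k-1}$ the real walk is at a $(k-1)$-deep vertex of the trap in which the idealized walk is caught.

* If this trap is open in phase $k$, the idealized walk does nothing. The walk on $\widehat D_k$ stays in the trap, except with probability at most $8^{-(k-1)}$.
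* If it is not open, the walk on $\widehat D_k$ returns to its root. From there it can be coupled to follow the idealized walk, apart from excursions into finite dead ends.

In either case, except with a further probability $8^{-k}$, the two walks make the same number of visits to the origin in phase $k$, and the supposition holds again at time $t_k$. In phase $1$ both walks start at the origin, and only this last error occurs.

So the coupling succeeds forever with probability at least $1-2\sum_{k\ge1}8^{-k}=5/7$. By Lemma 6, with positive probability the walk on $(D_t)$ visits the origin finitely often, and with positive probability the walk on $(D'_t)$ visits it infinitely often. By Theorem B, both probabilities equal $1$. This proves Theorem A. ∎
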